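\documentclass[reqno,12pt]{amsart}
\usepackage[body={17cm,22cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,urlcolor=blue,citecolor=blue]{hyperref}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Zero-cycles over abelian extensions]{The Hasse principle for zero-cycles over the maximal abelian extension of a CM field}
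\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume that Tate--Shafarevich groups of abelian varieties are finite. Over the maximal abelian extension of a number field containing a CM field, we prove the Hasse principle for zero-cycles of degree one on all smooth projective geometrically simply connected varieties. This includes smooth hypersurfaces of dimension at least two and of any degree. The main step is a cyclicity theorem: the odd part of the index is killed by a single anticyclotomic extension, of the smallest possible degree.

\medskip
\noindent R\'esum\'e. Sous l'hypoth\`ese de finitude des groupes de Tate--Shafarevich, le principe de Hasse pour les z\'ero-cycles de degr\'e un vaut pour toute vari\'et\'e projective lisse g\'eom\'etriquement simplement connexe sur l'extension ab\'elienne maximale d'un corps de nombres contenant un corps CM.
\end{abstract}

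\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically integral variety over a field. Its \emph{index} $\ind(X)$ is the greatest common divisor of the degrees of its closed points. Over a number field, conjectures of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (see \cite{CT95}) predict that the Brauer--Manin obstruction accounts for every failure of the local-global principle for the condition $\ind(X)=1$.

Now replace the number field by its maximal abelian extension. The Brauer groups of this field and of its localizations vanish. For simply connected varieties one therefore expects the Hasse principle itself. For hypersurfaces of low degree, this is the version for zero-cycles of Artin's question whether such a field is $C_1$. The vanishing of Brauer groups does not settle the matter: over some fields of cohomological dimension one there are cubic surfaces of index $3$ (\cite{CTM}). Theorem \ref{main} below establishes the expected Hasse principle when the number field contains a CM field. It uses the finiteness hypothesis under which the conjecture is known for curves over number fields.

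\medskip
Here are the statements. The finiteness hypothesis is:
\begin{equation}\label{fin}
\text{$\Sha(A)$ is finite for every abelian variety $A$ over a number field.}
\end{equation}
If $\Omega$ is an algebraic extension of $\Q$ and $v$ is a place of $\Omega$, we write $\Omega_v$ for the union of the completions at $v$ of the number fields contained in $\Omega$.

\begin{thm}\label{main}
Assume \eqref{fin}. Let $F$ be a CM field and $\Omega$ an algebraic extension of $F^{\ab}$. Let $X$ be a smooth projective geometrically integral $\Omega$-variety such that $\Pic(\overline X)$ is torsion-free. If $X$ has a zero-cycle of degree one over every $\Omega_v$, then it has one over $\Omega$.
\end{thm}

The theorem applies to $\Omega=k^{\ab}$ for every number field $k\supset F$, and to the maximal metabelian extension of $\Q$. The condition on the Picard group holds whenever $\overline X$ is simply connected. There is no condition on the dimension or on the Kodaira dimension.

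Earlier results, which are proved over number fields, concern varieties with a special geometry. They cover curves under \eqref{fin} (Saito \cite{Sai}), conic bundles (Salberger \cite{Sal}), and many rationally connected fibrations and homogeneous spaces (Harpaz and Wittenberg \cite{HW16,HW20}). Under \eqref{fin}, Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS} recently treated sufficiently general surfaces $y^2=f_1(x_1)f_2(x_2)$. In a related direction, \c Ciperiani and Wiles \cite{CW} used Heegner points to produce solvable points on everywhere locally soluble genus one curves over $\Q$ with semistable Jacobian.

We deduce Theorem \ref{main} from the following result over number fields, together with a separate argument at the prime $2$. It is an analogue of the classical fact that a central simple algebra over a number field has a cyclic splitting field whose degree is its index.

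\begin{thm}\label{cyclic}
Assume \eqref{fin}. Let $F$ be a CM field with maximal totally real subfield $k$, and let $S$ be a finite set of places of $k$. Let $X$ be a smooth projective geometrically integral $k$-variety with points in all completions, such that $\Pic(\overline X)$ is torsion-free. Let $n$ be the odd part of $\ind(X)$.

Then there is a cyclic extension $K/F$ of degree $n$, dihedral over $k$ and totally split above $S$, such that $\ind(X_K)$ is a power of $2$.
\end{thm}

The degree of any extension of $F$ with this last property is a multiple of $n$, so the degree in the theorem is optimal.

\medskip
The idea of the proof is as follows. Suppose that $n$ is a power of an odd prime $\ell$. We take a general curve $C$ mapping to $X$, with Jacobian $J$, and a divisor class $P$ on $C$ of degree $nu$ with $\ell\nmid u$. To write $P$ as a norm from $K$ is to find a point on a torsor under $B=\ker(R_{K/F}J\to J)$. We choose the ramification of $K/F$ so that the dual of the $\ell^\infty$-Selmer group of $B$ has a single generator over $\Z_\ell[t]/(1+t+\dots+t^{n-1})$. The dihedral symmetry forces this module to have positive rank at each nontrivial character of $\Gal(K/F)$. It is therefore free, and the $\ell$-primary part of $\Sha(B)$ is divisible.

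Several ingredients have a history. Proving that a torsor is trivial by shrinking a Selmer group and then invoking the Cassels--Tate pairing is Swinnerton-Dyer's method \cite{SD}. Its version for quadratic twists is developed in \cite{MR10,HS,CSS}, and the use of a nodal prime to adjust parity comes from \cite{HS,CSS}. The auxiliary primes and transverse conditions are those of Kolyvagin systems (see \cite{How}). The parity argument for dihedral twists is due to Mazur and Rubin \cite{MR07}. Anticyclotomic extensions were used to split elements of $\Sha$ in \cite{CW}.

\begin{cor}\label{cor}
Assume \eqref{fin}, and let $k$ be a number field containing a CM field. Let $X\subset\PP^N$, $N\ge3$, be a smooth hypersurface of degree $d$ over $k^{\ab}$. Then $X$ has a zero-cycle of degree one in each of the following cases:

(1) $d\le N$;

(2) $X$ has an equation with algebraic integer coefficients whose reduction modulo each prime is nonzero and has a factor of multiplicity one.
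\end{cor}

At odd primes the method needs the quadratic extension $F/k$, so it does not reach $\Q^{\ab}$. It produces zero-cycles, and not rational points.

\medskip
The article is organized as follows. In \S\ref{s2} we construct a pencil of curves mapping to $X$. In \S\ref{s3} we show that a condition on a Selmer group modulo $\ell$ implies that $P$ is a norm. In \S\ref{s4} we choose the ramified primes so that this condition holds. The prime $2$ is treated in \S\ref{s5}. These results are combined in \S\ref{s6}.

\medskip
\textbf{Conventions and notation.}
A variety is \emph{nice} if it is smooth, projective and geometrically integral. For a field $k$ we put $\Gamma_k=\Gal(\bar k/k)$. For a nice complex variety, the Picard group is torsion-free if and only if $H_1(-,\Z)=0$.

Let $k$ be a number field. A $k$-variety is \emph{locally soluble} if it has points in all completions. If $C$ is a nice locally soluble curve, the Hasse principle for Brauer groups gives
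\begin{equation}\label{pic}
\Pic(C_K)=\Pic(\overline C)^{\Gamma_K}\quad\text{for every finite extension }K/k.
\end{equation}
We use Hilbert's irreducibility theorem together with weak approximation at finitely many places (\cite{Ek}).

Let $A$ be an abelian variety over $k$. The \emph{Kummer subgroup} of $H^1(k_v,A[m])$ is the kernel of the map to $H^1(k_v,A)$. At a place of good reduction not dividing $m$ it is the unramified subgroup $H^1_{\ur}$. Once a prime $\ell$ is fixed, $\Sel(A)\subset H^1(k,A[\ell^\infty])$ denotes the $\ell^\infty$-Selmer group. We use two properties of the Cassels--Tate pairing between $\Sha(A)$ and $\Sha(A^\vee)$ (\cite{Ta}, see also \cite{PS}). It is nondegenerate modulo the maximal divisible subgroups. If a line bundle $\mathcal L$ on $A$ defines $\varphi_{\mathcal L}:A\to A^\vee$, then
\begin{equation}\label{alt}
\langle x,\varphi_{\mathcal L}(x)\rangle=0\qquad(x\in\Sha(A)).
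\end{equation}
It suffices here that the class of $\mathcal L$ in $\Pic(\overline A)$ be Galois invariant.

\section{Pencils of curves with large monodromy}\label{s2}

Throughout this section $k$ is a number field and $\ell$ is any prime.

\begin{lem}\label{fib}
Let $V$ be a nice locally soluble $k$-variety and $f:V\to\PP^1$ a surjective morphism with geometrically integral fibres. There are a finite set $S_0$ of places and nonempty open sets $U_v\subset\PP^1(k_v)$, for $v\in S_0$, such that every smooth fibre over a point $t\in\PP^1(k)$ lying in all the $U_v$ is locally soluble.
\end{lem}

\begin{proof}
Spread out $f$ to a flat projective morphism with geometrically integral fibres. By the Lang--Weil estimate and Hensel's lemma, for $v$ outside a finite set $S_0$ every fibre over a $k_v$-point has a $k_v$-point. For $v\in S_0$, the set $V(k_v)$ is Zariski dense, so it contains a point where $f$ is smooth. Apply the implicit function theorem there.
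\end{proof}

\begin{prop}\label{pencil}
Let $X$ be a nice locally soluble $k$-variety with $\Pic(\overline X)$ torsion-free, and let $n$ be the $\ell$-part of $\ind(X)$. There are a nice locally soluble surface $Y$ and morphisms $Y\to X$ and $f:Y\to\PP^1$ with the following properties.

(1) The geometric fibres of $f$ are integral curves of arithmetic genus $g\ge5$, smooth except for at most one node.

(2) Some line bundle $\mathcal P$ on $Y$ has degree $nu$ on the fibres, with $\ell\nmid u$.

(3) Some line bundle on $Y$ restricts to a theta characteristic on every smooth fibre. Over $\mathbb C$, the monodromy group is the stabilizer in $\Sp_{2g}(\Z)$ of the corresponding quadratic form on $\F_2^{2g}$.

(4) There is a singular fibre. If a real embedding of $k$ is given in advance, we may require that some singular fibre lie over a real point.
\end{prop}

\begin{proof}
Multiplying $X$ by $\PP^2$, we may assume that $\dim X\ge2$. Choose a closed point $x$ whose degree has $\ell$-part $n$.

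Suppose that $\dim X\ge3$. Blow up $x$, and take a very ample line bundle which restricts to $\mathcal O(1)$ on the exceptional divisor. The geometric members of a Lefschetz pencil are connected and normal, hence integral. By Lemma \ref{fib} some smooth member is locally soluble. It contains a hyperplane of the exceptional divisor, so it has a $k(x)$-point. Its first homology group vanishes by the Lefschetz theorem. Since it maps to $X$, its index has $\ell$-part $n$. By induction we may assume that $X$ is a surface.

Let $Y_0$ be the blow-up of $x$, with exceptional divisor $E$ and canonical divisor $\omega$. Let $H$ be ample and put $L=\omega+2mH$, where $m$ is a large multiple of $\ell n$. Then $L$ is very ample and
\[
(L\cdot E)\equiv-\deg x\pmod{\ell n}.
\]
We take for $Y$ the total space of a Lefschetz pencil in $|L|$, and for $\mathcal P$ the pull-back of $\mathcal O(E)$. This gives (2). By adjunction, $\omega+mH$ cuts out a theta characteristic, and $g\ge5$ for large $m$.

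Since $H_1(Y_0(\mathbb C),\Z)=0$, the vanishing cycles generate the first homology of a smooth fibre. Up to sign they form a single orbit under monodromy. In particular they are nonzero, which gives (1). For large $m$, the system $|L|$ has a member whose only singularity is of type $E_6$, and it induces a versal deformation of this singularity. Thus there are six vanishing cycles with intersection diagram $E_6$. We now apply Janssen's theorem (\cite{Ja}, in the form given in \cite{Be}). It says that the group of a unimodular skew-symmetric vanishing lattice containing such a configuration is either the full symplectic group or the stabilizer of a quadratic form modulo $2$. As our group fixes the theta characteristic, we obtain (3).

There are singular fibres, because the monodromy is nontrivial. Suppose that a real embedding is given. As $Y_0(\mathbb R)\neq\emptyset$, the real points of the conormal variety are Zariski dense, so the dual hypersurface has a smooth real point. A real line meeting it transversally there, and every nearby real line, has a real point of intersection with it. We choose the Lefschetz pencil over $k$ close to such a line. This gives (4).
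\end{proof}

By (3), the monodromy group surjects onto $\Sp_{2g}(\Z/m)$ for odd $m$, and its image modulo $2$ is the orthogonal group of the quadratic form.

For a smooth fibre $C_t$ we write $J_t$ for its Jacobian and $P_t$ for the class of $\mathcal P$ on it. We put
\[
Z_t=\{D\in\Pic^u_{C_t}:\ nD=P_t\},
\]
a torsor under $J_t[n]$. If $t$ is rational and $C_t$ is locally soluble, then $n$ is the $\ell$-part of $\ind(C_t)$.

\begin{lem}\label{node}
Let $t_0\in\PP^1(\bar k)$ be a point with singular fibre. Let $\sigma\in\Gamma_k$ be the identity or a complex conjugation, and assume that it fixes $t_0$. Let $E_0/k$ be a finite Galois extension. There is a set of finite places $w$ of positive density, with Frobenius conjugate to $\sigma$ on $E_0$, such that the following holds for all $t$ in a nonempty open subset of $\PP^1(k_w)$:

(1) $C_t$ is smooth, and $J_t$ has semi-abelian reduction of toric rank one, with cyclic geometric component group of even order;

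(2) all points of $Z_t$ and of $J_t[n]$ are rational over the unramified extension of $k_w$ whose degree is the order of $\sigma$.
\end{lem}

\begin{proof}
We may assume that $t_0\ne\infty$. The $Z_t$ form a finite \'etale cover of an open subset of the line. For a suitable even integer $m$, the substitution $t=t_0+x^m$ splits this cover over $\bar k((x))$. The splitting involves finitely many algebraic Laurent series. By Eisenstein's theorem it is defined over $\mathcal O_{E}[1/N][[x]][1/x]$ for some integer $N$ and some finite Galois extension $E/k$ containing $E_0$ and $t_0$.

Take a sufficiently large place of $E$ with Frobenius $\sigma$, lying over a place $w$ of $k$. Then $t_0\in k_w$. Specializing $x$ to a uniformizer $\pi$ of $k_w$ gives (2) for $t=t_0+\pi^m$. The reduction of $C_t$ is an integral curve with one node, of thickness $m$, which gives (1). Both properties persist in a neighbourhood of $t$.
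\end{proof}

\section{Selmer groups of anticyclotomic twists}\label{s3}

Throughout this section and the next, $F$ is a CM field, $k$ is its maximal totally real subfield and $c\in\Gamma_k$ is a complex conjugation. We fix an odd prime $\ell$ and a power $n=\ell^r>1$. We also fix a nice locally soluble curve $C$ over $k$ of genus $g\ge3$, with Jacobian $J$, and a class $P\in\Pic(C)$ of degree $nu$. We assume:

\smallskip
(H1) the image of $\Gamma_{F(\mu_n)}$ acting on $J[n]$ is $\Sp(J[n])$;

(H2) the class $P$ is not divisible by $\ell$ in $\Pic(C)$.
\smallskip

Put $M=J[\ell]$ and $Z=\{D\in\Pic^u_C:nD=P\}$. Let $s\in H^1(k,J[n])$ be the class of $Z$, and let $\bar s\in H^1(k,M)$ be its image under multiplication by $n/\ell$. Thus $\bar s$ is the class of $\{D:\ell D=P\}$, and it is nonzero by (H2) and \eqref{pic}. As $\ell$ is odd, it remains nonzero over $F$. Since $C$ is locally soluble, $s$ and $\bar s$ lie in the Kummer subgroup at every place.

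\subsection{The residual Selmer group}

\begin{defi}
A finite place $q\nmid\ell$ of $k$ is \emph{admissible} if:

(1) $q$ is inert in $F$ and its norm is congruent to $-1$ modulo $n$;

(2) $J$ has semi-abelian reduction at $q$ and $J[n]$ is unramified at $q$;

(3) as a $\Gamma_{F_q}$-module, $J[n]$ is the direct sum of a trivial module and a module with no nonzero invariants;

(4) $Z(F_q)\neq\emptyset$.
\end{defi}

Let $q$ be admissible. The plane $H^1(F_q,\F_\ell)$ is the sum of the unramified line, on which $\Gal(F/k)$ acts trivially, and a line $\langle\chi_q\rangle$ on which it acts by $-1$. We have
\[
H^1(F_q,M)=H^1(F_q,\F_\ell)\otimes M(F_q)=H^1_{\ur}(F_q,M)\oplus\chi_q\cdot M(F_q).
\]
The second summand is the \emph{transverse subgroup}. Since $\chi_q\cup\chi_q=0$, it is its own annihilator under the local Tate pairing. The Kummer subgroups have the same property.

For a finite set $Q$ of admissible places, let
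\[
\mathcal S(Q)\subset H^1(F,M)
\]
be the group of classes which are transverse at the places of $Q$ and lie in the Kummer subgroup at all other places. It contains $\bar s$, by condition (4).

\begin{defi}
A surjective character $\chi:\Gamma_F\to\Z/n$ is \emph{adapted to $Q$} if:

(1) $\chi(c\gamma c)=-\chi(\gamma)$ for all $\gamma\in\Gamma_F$;

(2) $\chi$ is totally ramified at the places of $Q$ and unramified elsewhere;

(3) $\chi$ is locally trivial at every place outside $Q$ which divides $\ell$ or at which $J$ has bad reduction.
\end{defi}

Such a character defines a cyclic extension $K/F$ of degree $n$, dihedral over $k$. At $q\in Q$, its reduction modulo $\ell$ spans $\langle\chi_q\rangle$. The rest of this section proves the following statement.

\begin{prop}\label{norm}
Assume \eqref{fin}. If $\mathcal S(Q)=\langle\bar s\rangle$ and $\chi$ is adapted to $Q$, then $C_K$ has a divisor of degree $u$.
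\end{prop}

\subsection{The kernel of the norm}

Fix $\chi$ adapted to $Q$, and let $t$ be the generator of $G=\Gal(K/F)$ with $\chi(t)=1$. For a Galois lattice $\Lambda$ we write $J_\Lambda$ for the abelian variety whose geometric points are $J(\bar k)\otimes\Lambda$, with the diagonal Galois action. Let $I\subset\Z[G]$ be the augmentation ideal and put $B=J_I$, an abelian variety over $F$. Explicitly,
\[
B(\bar k)=\Big\{(b_i)_{i\in\Z/n}\in J(\bar k)^n:\ \sum b_i=0\Big\},\qquad
(\gamma b)_i=\gamma(b_{i-\chi(\gamma)}),\qquad (tb)_i=b_{i-1}.
\]
The diagonal identifies $J[n]$ with $B[t-1]$. The group $\Sel(B)$ is a module over the reduced local ring
\[
R=\Z_\ell[t]/(1+t+\dots+t^{n-1}),\qquad \mathfrak m=(\ell,t-1).
\]

\begin{lem}\label{socle}
The inclusion $M\subset B$ identifies $\Sel(B)[\mathfrak m]$ with a subgroup of $\mathcal S(Q)$.
\end{lem}

\begin{proof}
All composition factors of the $\Gamma_F$-module $B[\ell^\infty]$ are isomorphic to $M$, which is simple and nontrivial by (H1). So no subquotient has nonzero invariants. Taking cohomology first for the endomorphism $t-1$ of $B[\ell^\infty]$, and then for the endomorphism $\ell$ of $J[n]$, we obtain
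\[
H^1(F,M)\xrightarrow{\ \sim\ }H^1(F,B[\ell^\infty])[\mathfrak m].
\]
It remains to check that a class $x\in H^1(F_v,M)$ which dies in $H^1(F_v,B)$ satisfies the local condition defining $\mathcal S(Q)$.

If $\chi$ is trivial at $v$, a coordinate projection $B\to J$ is defined over $F_v$, so $x$ is in the Kummer subgroup. At any other place $v\notin Q$, both $J$ and $B$ have good reduction and $v\nmid\ell$. The image of $x$ in $H^1(F_v,B[\ell])$ is then unramified, and so is $x$.

Let $v=q\in Q$. Choose an inertia element $\gamma_0$ with $\chi(\gamma_0)=1$. It acts on $J[\ell^\infty]$ as $1+\nu$, where $\nu^2=0$ and $\nu$ kills $J[n]$. If $b\in B[\ell^\infty]$ is fixed by $\gamma_0$, then $b_i=(1+i\nu)b_0$ for $0\le i<n$, and
\[
0=\sum b_i=n\Big(1+\frac{n-1}{2}\,\nu\Big)b_0 .
\]
Hence $b_0\in J[n]$ and $b$ is diagonal. We have shown that
\begin{equation}\label{inv}
B[\ell^\infty](F_q)=J[n](F_q).
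\end{equation}

Since $q\nmid\ell$, the class $x$ dies in $H^1(F_q,B[\ell^\infty])$. Thus it is represented by a cocycle $\gamma\mapsto\gamma b-b\in M$ with $b\in B[\ell^\infty]$. The points $\ell b$ and $y=(t-1)b$ are rational over $F_q$, so they are diagonal by \eqref{inv}. In particular $\ell y=(t-1)\ell b=0$. Therefore
\[
y\in M(F_q),\qquad b_i=b_0-iy,\qquad \ell b_0\in J[n](F_q).
\]
The relation $\sum b_i=0$ gives $nb_0=0$. By condition (3) of admissibility, $J[n](F_q)$ is a free $\Z/n$-module. Its element $\ell b_0$ is killed by $n/\ell$, so it is divisible by $\ell$ in $J[n](F_q)$. Thus $b_0\in J[n](F_q)+M$. Subtracting the diagonal point $b_0$ from $b$ does not change the class $x$, and the cocycle becomes $\gamma\mapsto\chi(\gamma)y$. So $x$ is transverse.
\end{proof}

For $1\le j\le r$, let $\Phi_j$ be the cyclotomic polynomial of order $\ell^j$, and let $I_j\subset I$ be the kernel of $\Phi_j(t)$. This lattice is free of rank one over $\mathcal O_j=\Z[t]/(\Phi_j)$. The abelian subvariety $A_j=J_{I_j}$ of $B$ satisfies $A_j[t-1]=M$. By the first lines of the preceding proof, $\Sel(A_j)$ injects into $\Sel(B)$.

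\begin{lem}\label{rank}
If $\mathcal S(Q)=\langle\bar s\rangle$, then $\Sel(A_j)$ is infinite for every $j$.
\end{lem}

\begin{proof}
We first check that $\bar s\in\Sel(A_j)$. It is zero at the places of $Q$. Where $\chi$ is locally trivial, the inclusion $M\subset A_j$ has the form $m\mapsto m\otimes e$ with $e\in I_j$. It extends to a homomorphism $J\to A_j$ over the completion, so $\bar s$ dies in $H^1(F_v,A_j)$. At the remaining places $\bar s$ is unramified and $A_j$ has good reduction.

By Lemma \ref{socle}, the kernel of $t-1$ on $\Sel(A_j)$ is therefore exactly $\langle\bar s\rangle$. Suppose that $\Sel(A_j)$ is finite. Then it equals $\Sha(A_j)[\ell^\infty]$, and it is a nonzero cyclic module over the discrete valuation ring $\mathcal O_j\otimes\Z_\ell$.

Let $\Lambda=\mathcal O_j\oplus\mathcal O_j$ be the lattice induced from $I_j$ to the dihedral group $\Gal(K/k)$. The generator of $G$ acts by $(t,t^{-1})$ and $c$ exchanges the factors. The ring $\mathcal O_j$ acts diagonally. We have $J_\Lambda=R_{F/k}A_j$, and hence $\Sha(J_\Lambda)=\Sha(A_j)$ as $\mathcal O_j$-modules.

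Choose a linear form $f:\mathcal O_j\to\Z$ such that $(x,y)\mapsto f(xy)$ is a perfect pairing; the last coordinate in the basis $1,t,t^2,\dots$ will do. For $\alpha\in\mathcal O_j$, the quadratic form $(x,y)\mapsto f(\alpha xy)$ on $\Lambda$ is Galois invariant. Write it as $\sum_{a\le b}m_{ab}X_aX_b$ in a basis of $\Lambda$. Let $\mathcal B$ be the Poincar\'e bundle on $J\times J$, and put
\[
\mathcal L_\alpha=\bigotimes_{a\le b}(p_a,p_b)^*\mathcal B^{\otimes m_{ab}}\ \in\ \Pic(\overline{J_\Lambda}).
\]
As $\mathcal B$ is symmetric and biadditive, this class depends only on the quadratic form. It is therefore Galois invariant. The homomorphism $\varphi_{\mathcal L_\alpha}$ is the tensor product of the principal polarization of $J$ with the associated bilinear form. Hence $\varphi_{\mathcal L_1}$ is an isomorphism and $\varphi_{\mathcal L_\alpha}=\varphi_{\mathcal L_1}\circ\alpha$.

Let $z$ generate $\Sha(J_\Lambda)[\ell^\infty]$. By \eqref{alt}, $\langle z,\varphi_{\mathcal L_1}(\alpha z)\rangle=0$ for all $\alpha$. Nondegeneracy gives $z=0$, a contradiction.
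\end{proof}

\begin{proof}[Proof of Proposition \ref{norm}]
By Lemma \ref{socle} and Nakayama's lemma, the Pontryagin dual of $\Sel(B)$ is isomorphic to $R/\mathfrak a$ for some ideal $\mathfrak a$. By Lemma \ref{rank}, $R/(\mathfrak a,\Phi_j)$ is infinite for every $j$. So $\mathfrak a$ lies in all the minimal primes $(\Phi_j)$ of $R$, and $\mathfrak a=0$. Since $R$ has no $\Z_\ell$-torsion, $\Sel(B)$ is divisible. By \eqref{fin}, its quotient $\Sha(B)[\ell^\infty]$ vanishes.

Consider the torsor under $B$ given by
\[
T=\Big\{(D_i)_{i\in\Z/n}\in(\Pic^u_C)^n:\ \sum D_i=P\Big\},
\]
with the same twisted Galois action as $B$. It contains $Z$ diagonally, so its class is the image of $s$ and is killed by $n$. It has points at the places of $Q$, because $Z$ does. It has points where $\chi$ is locally trivial, because $C$ does. At the other places $s$ is unramified and $B$ has good reduction, so it has points there too.

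Thus $T$ has an $F$-point. Its coordinate $D_0$ is fixed by $\Gamma_K$, and we conclude by \eqref{pic}.
\end{proof}

\section{Choice of the ramified primes}\label{s4}

We keep the notation and hypotheses of \S\ref{s3}. Hypothesis \eqref{fin} is not used in this section.

\begin{prop}\label{primes}
Suppose that there is an admissible place $w$ at which $J$ has toric rank one and $J[n]\subset J(F_w)$. Let $S$ be a finite set of places of $k$ not containing $w$. Then there are a finite set $Q$ of admissible places with $\mathcal S(Q)=\langle\bar s\rangle$ and a character adapted to $Q$ which is locally trivial above $S$.
\end{prop}

We use $w$ to adjust the parity, then lower the dimension, and finally add one more prime so that the character exists.

\begin{lem}\label{parity}
One of $\mathcal S(\emptyset)$ and $\mathcal S(\{w\})$ has odd dimension.
\end{lem}

\begin{proof}
Let $L$ and $L'$ be the Kummer and transverse subgroups of $H^1(F_w,M)=\Hom(\Gamma_{F_w},M)$. Both have dimension $2g$. For two self-dual Selmer structures modulo an odd prime, the difference of the dimensions of the Selmer groups has the parity of the sum of the local terms $\dim L_v/(L_v\cap L'_v)$ (\cite[Thm.~1.4]{MR07}). It is therefore enough to prove that $\dim(L\cap L')=1$.

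The torus in the reduction of $J$ splits over $F_w$. Raynaud's uniformization gives a Galois equivariant homomorphism $\overline{F}_w^{\times}\to J(\overline F_w)$ which is injective on roots of unity. Let $\langle\delta\rangle\subset M$ be the image of $\mu_\ell$. The Kummer classes of the points coming from $F_w^\times$ fill out $\Hom(\Gamma_{F_w},\langle\delta\rangle)$. Hence $\chi_w\delta\in L\cap L'$.

Conversely, $J(F_w)/\ell$ is generated by $\ell$-power torsion points. For $\gamma$ in the inertia group, $\gamma-1$ maps $J[\ell^\infty]$ into the image of $\mu_{\ell^\infty}$. So every element of $L$ maps inertia into $\langle\delta\rangle$. Thus $L\cap L'=\langle\chi_w\delta\rangle$.
\end{proof}

Put $M^+=M$, and let $M^-$ be its twist by the quadratic character of $F/k$. Under $\Gal(F/k)$ we have a decomposition $\mathcal S(Q)=\mathcal S^+(Q)\oplus\mathcal S^-(Q)$. Here $\mathcal S^\pm(Q)\subset H^1(k,M^\pm)$ is defined by self-dual local conditions, and $\bar s\in\mathcal S^+(Q)$.

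By (H1), the coset $c\,\Gamma_{F(\mu_n)}$ induces on $J[n]$ all symplectic similitudes with multiplier $-1$. Decompose $J[n]$ into $g$ orthogonal hyperbolic planes. Let $\tau_0$ act on each plane by $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$. Let $\tau_1$ act by $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ on the first plane and as $\tau_0$ on the others. Both have multiplier $-1$, and $\tau_0^2-1=\tau_0$ is invertible.

\begin{lem}\label{lower}
Let $Q$ be a finite set of admissible places. Put $a^+=\dim\mathcal S^+(Q)-1$ and $a^-=\dim\mathcal S^-(Q)$. There are infinitely many admissible places $q$ such that adding $q$ to $Q$ has the following effect for each sign: $a^\pm$ decreases by one if it is positive, and increases by one if it is zero.
\end{lem}

\begin{proof}
Choose $x^+\in\mathcal S^+(Q)\smallsetminus\langle\bar s\rangle$ if $a^+>0$, and a nonzero $x^-\in\mathcal S^-(Q)$ if $a^->0$. We write the argument when both exist; otherwise omit the missing class.

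Let $E=F(J[n])$. The group $\Gal(E/F)$ contains the central element $-1$, so $H^1(\Gal(E/F),M)=0$. Hence $\bar s$, $x^+$, $x^-$ restrict to linearly independent homomorphisms $\Gamma_E\to M$. As $M$ is absolutely simple, together they map $\Gamma_E$ onto $M^3$. It follows by Nakayama's lemma that
\[
(s,x^+,x^-):\ \Gamma_E\longrightarrow J[n]\times M\times M
\]
is surjective.

Fix cocycles on $\Gamma_k$ representing the three classes. Choose $\tau\in c\,\Gamma_{F(\mu_n)}$ acting as $\tau_1$. It has eigenvalue $1$ on both $M^+$ and $M^-$. Multiplying $\tau$ on the left by an element of $\Gamma_E$, we can arrange that
\[
s(\tau)=0,\qquad x^\pm(\tau)\notin(\tau-1)M^\pm .
\]
By Chebotarev's theorem there are infinitely many places $q$ of good reduction with Frobenius $\tau$ in a finite Galois extension through which all these data factor. Such a place is admissible, and $x^\pm$ is nonzero at $q$.

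The space $H^1(k_q,M^\pm)$ is a plane with a nondegenerate symmetric pairing. Its two isotropic lines are the unramified line and the transverse line. Consider the classes satisfying the conditions of $\mathcal S^\pm(Q)$ away from $q$. By Poitou--Tate duality, their image in this plane is its own annihilator, so it is one of the two lines. If $\mathcal S^\pm(Q)$ has nonzero image at $q$, it is the unramified line, and adding $q$ lowers the dimension by one. Otherwise it is the transverse line, and adding $q$ raises the dimension by one. As $\bar s$ vanishes at $q$, the first case occurs exactly when $a^\pm>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{primes}]
By Lemma \ref{parity} we may start from a set $Q\subset\{w\}$ for which $a^++a^-$ is even. If both numbers are positive, Lemma \ref{lower} lowers their sum by two. If exactly one is zero, the other is at least two, and the lemma makes both positive without changing their sum. After finitely many steps we reach a set $Q$, disjoint from $S$, with $\mathcal S(Q)=\langle\bar s\rangle$.

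Enlarge $S$, keeping it disjoint from $Q$, so that it contains the archimedean places, the places above $\ell$ and the places of bad reduction outside $Q$, and so that the ring of $S$-integers of $F$ is principal. Let $U$ be the unit group of this ring. For an inert place $q$, let $\kappa_q$ be the residue field of $F_q$.

For each $q\in Q$ choose a surjection $\psi_q:\kappa_q^\times\to\Z/n$. Conjugation acts on $\kappa_q$ by raising to the norm of $q$, so $\psi_q(\bar x)=-\psi_q(x)$. Let $\psi:U\to\Z/n$ be the sum of the $\psi_q$.

Put $E'=F(\mu_n,U^{1/n})$ and fix an isomorphism of groups $\mu_n\simeq\Z/n$. As $n$ is odd, $F^\times/F^{\times n}$ injects into $F(\mu_n)^\times/F(\mu_n)^{\times n}$. Kummer theory thus gives $\Gal(E'/F(\mu_n))=\Hom(U,\Z/n)$. Let $h$ correspond to $-\psi/2$. It commutes with $c$, so $(ch)^2$ corresponds to $-\psi$.

Since $\Sp(J[n])$ is perfect, $E'$ and $F(J[n])$ are linearly disjoint over $F(\mu_n)$. We can therefore choose a place $q_0\notin S\cup Q$ whose Frobenius acts as $ch$ on $E'$ and as $\tau_0$ on $J[n]$. As $\tau_0^2-1$ is invertible, $H^1(F_{q_0},M)$ and $H^1(F_{q_0},J[n])$ vanish. So $q_0$ is admissible, and $Q'=Q\cup\{q_0\}$ satisfies $\mathcal S(Q')=\langle\bar s\rangle$.

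The $n$-th power residue symbol at $q_0$ is a surjection $\psi_{q_0}:\kappa_{q_0}^\times\to\Z/n$ which equals $-\psi$ on $U$. The sum of the $\psi_q$ over $q\in Q'$ is thus a character of
\[
\Big(\prod_{q\in Q'}\kappa_q^\times\Big)\Big/\,U .
\]
By class field theory, this is the Galois group of the maximal abelian extension of $F$ which is split above $S$, tame at $Q'$ and unramified elsewhere. The character is adapted to $Q'$.
\end{proof}

\section{The prime $2$}\label{s5}

In this section $K$ is a finite Galois extension of $\Q$. We remove one factor $2$ from the index at a time, using a new curve at each step.

\begin{lem}\label{orth}
Let $\theta$ be a nondegenerate quadratic form on $M=\F_2^{2g}$, $g\ge5$, with orthogonal group $O$.

(1) We have $H^1(O,M)=0$.

(2) The commutator subgroup of $O$ contains elements whose fixed spaces have dimensions $0$ and $2$.
\end{lem}

\begin{proof}
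Call $x$ \emph{nonsingular} if $\theta(x)=1$. The transvections $T_x$ in nonsingular vectors are conjugate and generate $O$. Every affine subspace of codimension at most $4$ contains a nonsingular vector, since its direction is not totally isotropic.

(1) Let $f$ be a cocycle. If $x\ne y$ are nonsingular and orthogonal, then $T_x$ and $T_y$ commute, so
\[
(T_y-1)f(T_x)=(T_x-1)f(T_y)\in\langle x\rangle\cap\langle y\rangle=0.
\]
For fixed $x$ these vectors $y$ span $x^\perp$. Hence $f(T_x)=a(x)x$ with $a(x)\in\F_2$. If $\langle x,y\rangle=1$, the relation $T_{x+y}=T_xT_yT_x$ gives $a(x+y)=a(x)+a(y)$.

For $v\in M$, put $\tilde a(v)=a(x)+a(x+v)$, where $x$ and $x+v$ are nonsingular. If $v$ is nonsingular, this equals $a(v)$. If $\theta(v)=0$, the possible $x$ are the nonsingular vectors of $v^\perp$. Two of them with $\langle x,x'\rangle=1$ give the same value, because
\[
a(x)+a(x')=a(x+x')=a(x+v)+a(x'+v).
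\]
Any two of them pair to $1$ with a common third one, so $\tilde a$ is well defined. Given $v$ and $v'$, choose $x$ such that $x$, $x+v$ and $x+v+v'$ are nonsingular; this shows that $\tilde a$ is additive. Thus $\tilde a=\langle m,-\rangle$ for some $m$, and $f$ is the coboundary of $m$.

(2) A product of transvections in linearly independent vectors fixes exactly their common orthogonal space. Take products of $2g$ and of $2g-2$ of them. These are products of an even number of conjugate involutions, so they lie in the commutator subgroup.
\end{proof}

\begin{prop}\label{two}
Assume \eqref{fin}. Let $X$ be a nice locally soluble $K$-variety with $\Pic(\overline X)$ torsion-free. Let $n>1$ be the $2$-part of $\ind(X)$. There is a positive integer $a$ such that $n\nmid\ind(X_{K(\sqrt a)})$.
\end{prop}

\begin{proof}
Apply Proposition \ref{pencil} over $K$ with $\ell=2$. By Lemma \ref{node} with $\sigma=1$, choose a large place $w$ of degree one as in that lemma. The rational prime $p$ below $w$ splits completely in $K$.

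We choose a fibre $C=C_t$, with Jacobian $J$, and put $M=J[2]$. For $\gamma\in\Gal(K/\Q)$, let $M_\gamma$ be the $2$-torsion of the conjugate Jacobian. Over $\overline\Q$, the conjugates of $t$ are independent coordinates on the affine space $R_{K/\Q}\mathbb A^1$. By Hilbert's theorem for this space, and by Lemmas \ref{fib} and \ref{node}, we can choose $t\in K$ such that:

(a) $C$ is locally soluble;

(b) the image of $\Gamma_K$ acting on $\bigoplus_\gamma M_\gamma$ is the product $\prod_\gamma O(M_\gamma)$ of the orthogonal groups;

(c) the conclusions of Lemma \ref{node} hold at $w$, and $J$ has good reduction at the other places above $p$.

Let $s\in H^1(K,M)$ be the class of $\{D:2D=P_t\}$. It is nonzero because $n$ divides $\ind(C)$, and it vanishes at $w$. For a positive integer $a$, let $\mathcal S_a\subset H^1(K,M)$ be the $2$-Selmer group of the quadratic twist $J^a$. By (a), $s\in\mathcal S_1$. Let $\Sigma_a$ be the set of rational primes which divide $2a$, ramify in $K$, or lie below a place of bad reduction of $J$.

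\medskip
\emph{Step 1. There is $a$ such that $s\in\mathcal S_a$ and $\dim\mathcal S_a$ is odd.}

Suppose that $\dim\mathcal S_1$ is even. By (c), an inertia group above $p$ acts trivially on all the $M_\gamma$. Take an element of it which acts on $\mu_p$ through a nonsquare. Multiply it by an element of the commutator subgroup of $\Gamma_K$ which has no nonzero fixed vector on any $M_\gamma$; this exists by (b) and Lemma \ref{orth}(2). Chebotarev's theorem gives a prime $q\notin\Sigma_1$, split in $K$, which is a nonsquare at $p$, is a square at the other primes of $\Sigma_1$, and satisfies $M(K_v)=0$ for all $v\mid q$.

For $v\mid q$ we then have $H^1(K_v,M)=0$. The local conditions defining $\mathcal S_1$ and $\mathcal S_q$ therefore agree outside $w$, and $s\in\mathcal S_q$. By Morgan's extension of Kramer's formula to principally polarized abelian varieties (\cite[\S10]{Mo}),
\[
\dim\mathcal S_q-\dim\mathcal S_1\equiv\sum_v\dim_{\F_2}J(K_v)/N J(K_v(\sqrt q))\pmod 2,
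\]
where $N$ is the local norm. Only $w$ contributes. The extension is unramified quadratic there, so the cokernel of the norm can be computed on the component group (\cite[\S4]{Ma}). This group is cyclic of even order and Frobenius acts on it by $\pm1$. In both cases the cokernel has order $2$. We take $a=q$.

\medskip
\emph{Step 2. If $s\in\mathcal S_a$ and $\dim\mathcal S_a\ge3$, there is a prime $q$ with $s\in\mathcal S_{aq}$ and $\dim\mathcal S_{aq}=\dim\mathcal S_a-2$.}

Choose $x_1,x_2\in\mathcal S_a$ with $s,x_1,x_2$ linearly independent, and fix cocycles representing them. Let $E/K$ be the splitting field of $\bigoplus M_\gamma$. By (b) and Lemma \ref{orth}(1), $H^1(\Gal(E/K),M)=0$. As $M$ is absolutely simple, the three classes map $\Gamma_E$ onto $M^3$. As $M$ has no nonzero coinvariants, they map the subgroup $[\Gamma_K,\Gamma_E]$ onto $M^3$ as well.

Using Lemma \ref{orth}(2), we can therefore find $\sigma$ in the commutator subgroup of $\Gamma_K$ such that
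\[
M_\gamma^\sigma=0\ \ (\gamma\ne1),\qquad\dim M^\sigma=2,\qquad s(\sigma)=0,
\]
and such that $x_1(\sigma),x_2(\sigma)$ form a basis of $M/(\sigma-1)M$. It acts trivially on roots of unity. Hence there is a prime $q\notin\Sigma_a$, split in $K$, with Frobenius $\sigma$ on these data, which is a square at all primes of $\Sigma_a$.

The local conditions for $\mathcal S_a$ and $\mathcal S_{aq}$ agree except at one place $v\mid q$. At this place $s$ vanishes and $\mathcal S_a$ maps onto the plane $H^1_{\ur}(K_v,M)$. Inertia at $v$ acts on $J^{aq}[2^\infty]$ through the ramified quadratic character. So the Kummer subgroup of $J^{aq}$ consists of the classes of the points of $M(K_v)$, and it meets $H^1_{\ur}(K_v,M)$ in zero.

By global reciprocity, an element of $\mathcal S_{aq}$ is orthogonal at $v$ to the image of $\mathcal S_a$. It is thus unramified at $v$, and hence zero at $v$. So $\mathcal S_{aq}$ is the kernel of $\mathcal S_a\to H^1_{\ur}(K_v,M)$, as required.

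\medskip
\emph{Step 3. Conclusion.}

Steps 1 and 2 give $a$ with $\mathcal S_a=\langle s\rangle$. The rational theta characteristic of $C$ gives a symmetric theta divisor on $J$, whose class is also Galois invariant on $J^a$. By \eqref{fin} and \eqref{alt}, $\Sha(J^a)[2]$ has even dimension. It is a quotient of $\mathcal S_a$, so it is zero.

Thus $s$ dies in $H^1(K,J^a)$, and hence in $H^1(K(\sqrt a),J)$. Its image in the latter group is the class of $\Pic_C^{nu/2}$. By \eqref{pic}, $C$ has a divisor of degree $nu/2$ over $K(\sqrt a)$, with $u$ odd. We push it forward to $X$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cyclic}}\label{s6}

Throughout this section we assume \eqref{fin}.

\begin{proof}[Proof of Theorem \ref{cyclic}]
A compositum of cyclic extensions of $F$ of coprime odd degrees, each dihedral over $k$, is cyclic over $F$ and dihedral over $k$. So it suffices to treat one odd prime $\ell$ dividing $\ind(X)$. From now on let $n$ be the $\ell$-part of $\ind(X)$.

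Apply Proposition \ref{pencil}, requiring a singular fibre over a point fixed by the complex conjugation $c$. Apply Lemma \ref{node} with $\sigma=c$ and $E_0=F(\mu_n)$. We obtain a place $w\nmid\ell$, which we take outside $S$ and outside the set $S_0$ of Lemma \ref{fib}.

By Hilbert's theorem, choose $t\in k$ in the open sets given by these two lemmas such that $C=C_t$ satisfies (H1). This curve is locally soluble. The class $P=P_t$ satisfies (H2), because $n$ divides $\ind(C)$. The place $w$ is admissible, $J$ has toric rank one at $w$, and $J[n]\subset J(F_w)$.

Propositions \ref{primes} and \ref{norm} give a cyclic extension $K/F$ of degree $n$, dihedral over $k$ and split above $S$, over which $C$ has a divisor of degree prime to $\ell$. Hence $\ell\nmid\ind(X_K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\dim X>0$. Descend $X$ to a number field $k_1$ with $F\subset k_1\subset\Omega$. It has points in all but finitely many completions of $k_1$. The space of places of $\Omega$ above the remaining places is compact. Each local zero-cycle of degree one is defined over a completion of a number field in $\Omega$. So, after enlarging $k_1$, we may assume that $X$ has index one over every completion of $k_1$.

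Over a local field, closed points of a smooth variety can be moved without changing their degree. Hence, for every large $d$, the variety $X$ has a reduced effective zero-cycle of degree $d$ over each completion of $k_1$. Choose such a $d\ge2$ prime to $\ind(X_{k_1})$, and let $X'\to\Sym^dX$ be a projective resolution. Then $X'$ is locally soluble.

The variety $X'$ is also geometrically simply connected. Indeed, over $\mathbb C$ we have $\pi_1(\Sym^dX)=H_1(X,\Z)=0$, and resolving quotient singularities does not change the fundamental group (\cite[Thm.~7.8]{Ko}). The Weil restriction $W=R_{k_1/\Q}X'$ is therefore a nice, locally soluble, geometrically simply connected $\Q$-variety.

Repeated use of Proposition \ref{two} gives a multiquadratic extension of $\Q$ over which $W$ has odd index. Theorem \ref{cyclic}, applied to $W$ over the maximal totally real subfield of $F$, gives a cyclic extension of $F$ over which the index of $W$ is a power of $2$. Both fields lie in $F^{\ab}$. So $\ind(W_\Omega)=1$.

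There are morphisms $W_\Omega\to X'_\Omega\to\Sym^dX_\Omega$. A point of $\Sym^dX_\Omega$ over an extension of degree $e$ gives a zero-cycle of degree $de$ on $X_\Omega$. Thus $\ind(X_\Omega)$ divides $d$. It also divides $\ind(X_{k_1})$, so it equals $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The variety $\overline X$ is simply connected, so we need only check the local hypothesis of Theorem \ref{main} for $\Omega=k^{\ab}$. The archimedean places are complex. At a place $v$ above $p$, the field $\Omega_v$ is an algebraic extension of $\Q_p$ containing its maximal unramified extension. It is $C_1$ by Lang's theorem \cite{La}, which gives a point in case (1). It is henselian with algebraically closed residue field, so in case (2) a smooth point of the reduction lifts to a point of $X$.
\end{proof}

\begin{thebibliography}{HW20}

\bibitem[Be]{Be} A. Beauville: \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Complex analysis and algebraic geometry, Lecture Notes in Math. 1194, Springer (1986), 8--18.

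\bibitem[CW]{CW} M. \c Ciperiani and A. Wiles: \emph{Solvable points on genus one curves}, Duke Math. J. 142 (2008), 381--464.

\bibitem[CT]{CT95} J.-L. Colliot-Th\'el\`ene: \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux 7 (1995), 51--73.

\bibitem[CTM]{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore: \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu 3 (2004), 1--16.

\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, F. Scavia and A. Skorobogatov: \emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves}, arXiv:2607.18906.

\bibitem[Ek]{Ek} T. Ekedahl: \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser (1990), 241--249.

\bibitem[HS]{HS} Y. Harpaz and A. Skorobogatov: \emph{Hasse principle for Kummer varieties}, Algebra Number Theory 10 (2016), 813--841.

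\bibitem[HW16]{HW16} Y. Harpaz and O. Wittenberg: \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016), 229--295.

\bibitem[HW20]{HW20} Y. Harpaz and O. Wittenberg: \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020), 775--805.

\bibitem[Ho]{How} B. Howard: \emph{The Heegner point Kolyvagin system}, Compositio Math. 140 (2004), 1439--1472.

\bibitem[Ja]{Ja} W. A. M. Janssen: \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983), 115--133.

\bibitem[Ko]{Ko} J. Koll\'ar: \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993), 177--215.

\bibitem[La]{La} S. Lang: \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952), 373--390.

\bibitem[Ma]{Ma} B. Mazur: \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972), 183--266.

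\bibitem[MR07]{MR07} B. Mazur and K. Rubin: \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007), 579--612.

\bibitem[MR10]{MR10} B. Mazur and K. Rubin: \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010), 541--575.

\bibitem[Mo]{Mo} A. Morgan: \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory 13 (2019), 839--899.

\bibitem[PS]{PS} B. Poonen and M. Stoll: \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999), 1109--1149.

\bibitem[Sai]{Sai} S. Saito: \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989), 371--404.

\bibitem[Sal]{Sal} P. Salberger: \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. 91 (1988), 505--524.

\bibitem[SD]{SD} P. Swinnerton-Dyer: \emph{Rational points on certain intersections of two quadrics}, in Abelian varieties (Egloffstein, 1993), de Gruyter (1995), 273--292.

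\bibitem[Ta]{Ta} J. Tate: \emph{Duality theorems in Galois cohomology over number fields}, Proc. Internat. Congr. Mathematicians (Stockholm, 1962), 288--295.

\end{thebibliography}
\end{document}
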